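\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\renewcommand{\P}{\mathcal P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\La}{\Lambda}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
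\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\md}{\operatorname{mod}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Stability conditions and twists on non-compact Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an arbitrary Gorenstein threefold singularity with a noncommutative crepant resolution. We show that the group of autoequivalences preserving the main component of the space of stability conditions is an extension of the group of standard symmetries of the smooth locus by a group generated by twists. This covers all toric Calabi-Yau threefolds, all local del Pezzo surfaces and all quotients of $\C^3$ by finite subgroups of $\mathrm{SL}(3,\C)$. For isolated singularities we decompose the whole component into translates of a single explicit region.
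\end{abstract}

\maketitle

\section{Introduction}

In \cite{B2} Bridgeland described an open subset of the space of stability conditions on the canonical bundle of $\PP^2$, and compared it with a covering of the complement of the discriminant in a Frobenius manifold. In this comparison loops around the discriminant correspond to twists in spherical objects. One consequence of the picture makes sense for any non-compact Calabi-Yau threefold: apart from the evident geometric ones, all symmetries of the main component of the space of stability conditions should be products of twists.

For $\mathcal O_{\PP^2}(-3)$ this was proved by Bayer and Macr\`i \cite{BM}, using the classification of stable bundles on the plane. As far as we know, the main component has not been described for any other crepant resolution containing a compact divisor. The purpose of this paper is to prove the statement for every threefold singularity with a noncommutative crepant resolution. No classification of stable objects is needed.

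The remainder of the introduction contains precise statements. The proofs occupy the three sections which follow.

\subsection{}
Let $(R,\m)$ be a singular, complete local, normal Gorenstein $\C$-algebra of dimension three with residue field $\C$. We assume that $R$ has a noncommutative crepant resolution \cite{VdB}. This is an algebra
\[\La=\End_R(M),\qquad M\text{ reflexive},\]
which has finite global dimension and is Cohen-Macaulay over $R$. We take $\La$ to be basic. Such algebras exist for Gorenstein quotient singularities, for Gorenstein toric singularities \cite{Bro}, and for anticanonical cones over del Pezzo surfaces \cite{VdB,BS}. Every projective crepant resolution of $\Spec R$ is derived equivalent to $\La$ \cite{VdB}.

Write $\CC=D^b(\md\La)$ for the derived category of finitely generated right modules. Let $\A$ be the category of finite length modules and $\D\subset\CC$ the subcategory of complexes with cohomology in $\A$. The Grothendieck group $K=K(\D)$ is a lattice with basis the simple modules. Let $\Stab$ be the manifold of stability conditions $\sigma=(Z,\P)$ on $\D$ \cite{B1} having the support property. The \emph{main component} $\Stab^\dagger$ is the one containing the stability conditions with heart $\A$. By an autoequivalence we always mean one defined by a two-sided tilting complex over $\C$. Those preserving $\Stab^\dagger$ form a group $\Aut^\dagger$.

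Suppose that $\La\to B$ is a homomorphism to a finite $R$-algebra supported on the singular locus, and that the complex of bimodules $[\La\to B]$, placed in degrees $0$ and $1$, is a two-sided tilting complex. We call its inverse $\Phi_B$ a \emph{twist}. There are triangles
\[\RHom_\La(B,E)\lra E\lra\Phi_B(E).\]
If $B=\End_\C(S)$ for a spherical module $S$, this is the twist $\Phi_S$ of Seidel and Thomas \cite{ST}. The general construction is due to Donovan and Wemyss \cite{DW} and Godinho \cite{Go}.

\begin{thm}\label{one}
Restriction to the smooth locus of $\Spec R$ gives an exact sequence
\[1\lra G\lra\Aut^\dagger\lra\Z\times\big(\Cl(R)\rtimes\Aut_\C(R)\big)\lra1,\]
and the group $G$ is generated by twists.
\end{thm}

\subsection{}
For isolated singularities we can say much more. Given $\theta\colon K\to\R$, let $\W_\theta\subset\A$ be the abelian category of modules $N$ with $\theta(N)=0$ and $\theta(N')\leq0$ for all submodules $N'$. We call $\Phi_B$ a \emph{deformation twist} if restriction of scalars identifies $\md B$ with $\W_\theta\neq0$ for some $\theta$ whose kernel in $K$ has rank one. Then $B$ is finite-dimensional, and is Morita equivalent to the noncommutative deformation algebra \cite{DW,Ka} of the $\theta$-stable modules.

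Let $\delta\in K$ be the class of a point. Its entries are the ranks of the indecomposable summands of $M$. Put
\[D=\{\sigma\in\Stab: Z(\delta)=i\text{ and }\A\subset\P((-1,1])\}.\]
Let $V$ be the set of homomorphisms $Z\colon K\to\C$ for which there are constants $c,C>0$ such that
\begin{equation}\label{ineq}
\Re Z(N)+C\,|\Im Z(N)|\geq c\dim N
\end{equation}
whenever $N\in\A$ is semistable for the slope $\Im Z/\dim$.

\begin{thm}\label{two}
Suppose that $R$ is an isolated singularity. Then $Z(\delta)$ is nowhere zero on $\Stab^\dagger$, and $\Stab^\dagger\cong\C\times\Stab^\dagger_n$, where $\Stab^\dagger_n$ is the component of $\{Z(\delta)=i\}$ containing $D$. There is a locally finite decomposition
\[\Stab^\dagger_n=\bigsqcup_{g\in G}g(D).\]
The central charge is injective on $D$, and maps a dense open subset of $D$ isomorphically onto the contractible set $\{Z\in V:Z(\delta)=i\}$. The group $G$ is generated by deformation twists.
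\end{thm}

In the examples of most interest for mirror symmetry the deformations are trivial. Call $\La$ \emph{graded of weight one} if $R$ and $M$ are the completions, at a homogeneous maximal ideal, of a finitely generated $\Z$-graded algebra and module, and the canonical module is generated in degree one.

\begin{thm}\label{three}
If $\La$ is graded of weight one then every deformation twist is a Seidel-Thomas twist. In particular, if $R$ is the anticanonical cone over a del Pezzo surface, or an isolated toric singularity, then $G$ is generated by Seidel-Thomas twists in stable modules.
\end{thm}

\subsection{}
The closest earlier results, besides \cite{B2,BM}, are those of Toda \cite{To} and of Hirano and Wemyss \cite{HW} on small resolutions, where a hyperplane arrangement controls everything. Hara and Hirano \cite{HH} study stability conditions on noncommutative crepant resolutions of isolated threefold singularities in connection with mutation. Certain invariant subspaces are described in \cite{BDG}.

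Our method is to exploit the fact that the Calabi-Yau dimension is three. If an object of $\CC$ agrees with $\La$ away from the closed point, and only maps to semistable objects with phases in an interval of length two, then it is the image of $\La$ under an autoequivalence. This is a version of Amiot's fundamental domain for the cluster category \cite{Am}, and of the intermediate extension of \cite{BBD}. We follow such objects as the stability condition moves. The ideals used to construct them are modelled on those of Iyama and Reiten \cite{IR}, and the use of slope functions to tilt $\A$ follows \cite{B3}.

The results fall short of the full picture of \cite{B2} in several respects. We do not construct a Frobenius structure, we do not find the relations between the twists, and we do not decide whether $\Stab$ is connected or $\Stab^\dagger$ is simply-connected.

\section{Tilting complexes from stability conditions}

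In this section we describe the stability conditions whose heart is a tilt of $\A$, and explain how a stability condition can give rise to an autoequivalence.

\subsection{Duality}\label{dual}
Let $U=\Spec R\setminus\{\m\}$. The algebra $\La$ is 3-Calabi-Yau \cite{IR}. For $F,F'\in\CC$ and $E\in\D$ one has
\begin{gather}
\RHom_R(\RHom(F,F'),R)\cong\RHom(F',F),\label{gd}\\
\Hom(E,F)\cong\Hom(F,E[3])^*.\label{cy}
\end{gather}
Morphisms in the Verdier quotient are given by
\begin{equation}\label{quot}
\Hom_{\CC/\D}(F,F'[k])=H^k(U,\RHom(F,F')).
\end{equation}
We also use the following facts \cite{Ri,Ke}. A tilting complex $F$ together with an isomorphism $\La\cong\End(F)$ determines a unique autoequivalence taking $\La$ to $F$ and inducing this isomorphism. If the data come from a complex of bimodules, the autoequivalence is the derived tensor product with that complex.

Given $\sigma\in\Stab$, define the \emph{spectrum} of an object $F\in\CC$ to be
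\[\Sp(F)=\{\phi\in\R:\Hom(F,E)\neq0\text{ for some }E\in\P(\phi)\}.\]
If two slicings are at distance less than $\epsilon$, each of the two spectra lies within $\epsilon$ of the other. For $E\in\D$ we write $E_{>a}\to E\to E_{\leq a}$ for the triangle cutting the Harder-Narasimhan filtration at phase $a$. We write $\sigma^c$ for the rotated stability condition, with central charge $e^{-i\pi c}Z$ and slices $\P(\phi+c)$. As usual $H=\{re^{i\pi\phi}:r>0,\ 0<\phi\leq1\}$.

The functor $F^\vee=\RHom(F,\La)$ exchanges $\La$ with $\La^{\mathrm{op}}$, which is also a noncommutative crepant resolution. For $E\in\D$ the object $E^*=E^\vee[3]$ is the vector space dual. A stability condition therefore has a dual, with
\[\P^*(\phi)=\P(1-\phi)^*,\qquad Z^*(E^*)=-\overline{Z(E)}.\]
By \eqref{cy} the spectrum of $F^\vee$ for the dual stability condition is $1-\Sp(F)$.

\subsection{Tilts of the standard heart}
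The conditions $\Sp(\La)\subset(-1,1]$ and $\A\subset\P((-1,1])$ are equivalent. Both say that the heart $\B=\P((0,1])$ is a tilt of $\A$. The torsion pair is then
\begin{equation}\label{tp}
\T=\A\cap\B,\qquad\F=\A\cap\B[-1].
\end{equation}
Since $\A$ has finitely many simple objects, the set
\[\U=\{\sigma\in\Stab:\A\subset\P((-1,1))\}\]
is open.

\begin{lemma}\label{chart}
A stability condition with $\A\subset\P((-1,1])$ is determined by its central charge. The central charge maps $\U$ isomorphically onto $V$. Both $V$ and its subset $\{Z(\delta)=i\}$ are contractible, and $\U\subset\Stab^\dagger$.
\end{lemma}

\begin{proof}
Nonzero objects of $\T$ have charge in $H$, and those of $\F$ have charge in $-H$. If $(\T',\F')$ is a second torsion pair with this property then $\T\cap\F'=\T'\cap\F=0$, so the two pairs agree.

Let $\sigma\in\U$ and put $\theta=\Im Z$. For some $\epsilon>0$ we have $\T\subset\P((0,1-\epsilon])$ and $\F\subset\P([-1+\epsilon,0])$. On these sectors $|Z|\leq\Re Z+C|\theta|$ for a suitable $C$. Summing over Harder-Narasimhan factors and using the support property gives \eqref{ineq} on $\T$ and on $\F$. A slope semistable module lies in $\T$ if $\theta>0$, and in $\F$ otherwise. Hence $Z\in V$.

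Conversely let $Z\in V$. Let $\T$ and $\F$ consist of the modules whose slope factors have $\theta>0$ and $\theta\leq0$ respectively. Then \eqref{ineq} holds on $\T$ and on $\F$, and $Z$ is a stability function on the tilt $\B$. If $E'\subset E$ in $\B$ then $H^{-1}(E')\subset H^{-1}(E)$ and $0\leq\theta(H^0(E'))\leq\theta(E)$. So by \eqref{ineq} the subobjects of $E$ with $\Re Z$ below a given bound have only finitely many classes. This implies the Harder-Narasimhan property \cite[Section 3]{Ba}.

By \eqref{ineq} again, dimension is bounded by a multiple of $|Z|$ on $\T$ and on $\F$. Moreover there is an $\epsilon>0$ such that phases are at most $1-\epsilon$ on $\T$ and at least $\epsilon$ on $\F[1]$. If $E\in\B$ is semistable with both cohomology modules nonzero then
\[\epsilon\leq\phi(H^{-1}(E)[1])\leq\phi(H^0(E))\leq1-\epsilon,\]
so the charges of both modules are bounded by a multiple of $|Z(E)|$. This is the support property. Finally $\P(1)\subset\F[1]$ has no maps to $\T$, so $(Z,\B)\in\U$.

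For fixed $\theta$ the possible $\Re Z$ form a convex set containing the function $\dim(-)-\dim(\delta)\,\theta$. This gives the contractibility. Since $\U$ contains stability conditions with heart $\A$, it lies in $\Stab^\dagger$.
\end{proof}

We shall often use the following consequence. If $\sigma\in\Stab^\dagger$ and an autoequivalence $g$ satisfies $\Sp(g\La)\subset(a,a+2]$, then $g\in\Aut^\dagger$. Indeed a rotation of $\sigma$ lies in $g(\U)$.

\subsection{Intervals of length two}
Fix $\sigma\in\Stab$ and a real number $a$.

\begin{lemma}\label{window}
If $\Sp(F)\subset(a,\infty)$ and $\Sp(F')\subset(-\infty,a+2]$ then
\[\Hom_\CC(F,F'[k])\lra\Hom_{\CC/\D}(F,F'[k])\]
is bijective for $k\leq0$ and injective for $k=1$.
\end{lemma}

\begin{proof}
The target is the colimit of the groups $\Hom(F,F''[k])$, where $F''$ runs over the cones of maps $E\to F'$ with $E\in\D$. By \eqref{cy} such a map factors through $E_{\leq a-1}$. So we may restrict to triangles $F'\to F''\to E'$ with $E'\in\P(\leq a)$. For these, $\Hom(F,E'[k])=0$ whenever $k\leq0$.
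\end{proof}

\begin{prop}\label{tilt}
Suppose that $\Sp(F)\subset(a,a+2]$. Let $\La\to\End(F)$ be a map of $R$-algebras such that $\La_\p\to\RHom(F_\p,F_\p)$ is an isomorphism on cohomology for all $\p\in U$. Then $F$ is a tilting complex and $\La\cong\End(F)$.
\end{prop}

\begin{proof}
Put $W=\RHom(F,F)$. Since $\La$ has depth three, $H^0(U,\La)=\La$ and $H^1(U,\La)=0$. By \eqref{quot} and Lemma \ref{window}, $H^0(W)=\La$ and $H^k(W)=0$ for $k<0$ and $k=1$. The remaining cohomology modules have finite length.

Dualise the triangle $\La\to W\to\tau_{\geq2}W$ over $R$ and use \eqref{gd}. We find $H^k(W)^*\cong H^{3-k}(W)=0$ for $k>3$, and an exact sequence
\[0\lra H^3(W)^*\lra\La\lra\Hom_R(\La,R)\lra H^2(W)^*\lra0.\]
The middle map is a map of reflexive modules which is an isomorphism over $U$, and hence is an isomorphism. Thus $W=\La$.

Since $\La$ has finite global dimension, $\RHom(F,-)$ gives a right adjoint to the inclusion of the thick subcategory generated by $F$. By \eqref{gd} the left and right orthogonals of this subcategory agree, so it is a direct factor of $\CC$. The centre of $\La$ is local, so it is all of $\CC$.
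\end{proof}

A \emph{modification} is an object $F\in\CC$ with an isomorphism $F\cong\La$ in $\CC/\D$. Let $\Gamma$ be the group of autoequivalences $g$ for which $g(\La)$ is a modification, compatibly with the left actions of $\La$. By Lemma \ref{window} and Proposition \ref{tilt}, a modification with spectrum in $(a,a+2]$ is unique if it exists, and equals $g(\La)$ for a unique $g\in\Gamma$.

Call a real number $c$
\begin{itemize}
\item \emph{good} if some modification has spectrum in $(c-1,c+1]$;
\item \emph{low} if some modification has spectrum in $(c,\infty)$;
\item \emph{high} if some modification has spectrum in $(-\infty,c]$.
\end{itemize}
These properties are unchanged when $\Gamma$ acts on $\sigma$. If $0$ is good we write $g(\sigma)\in\Gamma$ for the element with $\Sp(g(\sigma)\La)\subset(-1,1]$.

\begin{lemma}\label{trunc}
\emph{(a)} Let $X\to F\to E$ be a triangle with $E\in\D$, $\Sp(X)\subset(a,\infty)$ and $\Sp(F)\subset(-\infty,a+2]$. Then the fibre of $F\to E_{\leq a}$ has spectrum in $(a,a+2]$.

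\emph{(b)} If $c$ is low and $c+1$ is high then $c$ is good.
\end{lemma}

\begin{proof}
(a) The fibre is an extension of $X$ and $E_{>a}$, which gives the lower bound. It is also an extension of $E_{\leq a}[-1]$ and $F$, which by \eqref{cy} gives the upper bound.

(b) Take modifications $X$ and $F$ with spectra in $(c,\infty)$ and $(-\infty,c+1]$, and a diagram $X\leftarrow Y\to F$ whose maps have cones in $\D$. Let $E$ be the cone of $Y\to X$. The map $X\to E$ factors through $E_{>c}$. The fibre $X'$ of $X\to E_{>c}$ has spectrum in $(c-1,\infty)$, and $X'\to X$ factors through $Y$. Now apply (a) to $X'\to F$ with $a=c-1$.
\end{proof}

\section{Existence of modifications and wall-crossing}

We now show that $g(\sigma)$ continues to exist as $\sigma$ moves, and compute how it jumps.

\subsection{A finiteness lemma}
The Euler form identifies $K$ with the dual of $K(\CC)$. If $\p\subset R$ is a prime of height two and $L$ is a simple $\La_\p$-module, define $f_L\in K$ by
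\[\chi(P,f_L)=\operatorname{length}_{R_\p}\Hom(P_\p,L)\qquad(P\text{ projective}).\]
If $R_\p$ is regular then $\La_\p$ is a matrix algebra and $f_L=\delta$. So there are finitely many classes $f_L$, and $\Gamma$ fixes each of them. For $\theta\colon K\to\R$, let $\F_\theta\subset\A$ consist of the modules all of whose submodules have $\theta\leq0$.

\begin{lemma}\label{finite}
Let $Q$ be a finitely generated $\La$-module.

\emph{(a)} If $L$ is a simple quotient of $Q_\p$ then some finite length quotient of $Q$ has class a positive multiple of $f_L$.

\emph{(b)} Suppose that $\theta(f_L)\geq0$ for all $\p$ and $L$, with strict inequality when $L$ is a quotient of $Q_\p$. Then the quotients of $Q$ lying in $\F_\theta$ have bounded dimension.
\end{lemma}

\begin{proof}
(a) The image $Q'$ of $Q$ in $L$ is torsion-free over $R/\p$. Take $Q'/rQ'$ with $r\in\m\setminus\p$.

(b) The inequalities $\theta(f_L)\geq0$ define a rational polyhedral cone. So $\theta=\sum c_j([P_j]-[P_j'])$, where $c_j>0$ and each bracket is a difference of projectives lying in this cone. Fix $\p$. The top of $(P'_j)_\p$ is a summand of the top of $(P_j)_\p$, so
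\[(P_j)_\p\cong(P'_j\oplus E_j)_\p\]
for some finitely generated $E_j$. Put $E=\bigoplus E_j$. The projective module $E_\p$ maps onto every $L$ with $\theta(f_L)>0$, so there is a map $E^{\oplus n}\to Q$ which is surjective at $\p$. Choose $r\in\m\setminus\p$ such that these isomorphisms and this surjectivity hold over $R[1/r]$.

Let $N$ be a finite length quotient of $Q$, and put $e=\dim N/rN$. The kernel and cokernel of $r^k$ on $N$ have dimension at most $ke$. Hence, if two fixed finitely generated modules become isomorphic over $R[1/r]$, the dimensions of their spaces of maps to $N$ differ by $O(e)$. Thus
\[\theta(N)=\sum c_j\dim\Hom(E_j,N)+O(e).\]
The image of $E^{\oplus n}\to N$ has codimension $O(e)$. It lies in the span of the images of a fixed finite set of $R$-module generators of $E$ under all maps $E\to N$. It follows that $\theta(N)\geq\epsilon\dim N-O(e)$ for some $\epsilon>0$ independent of $N$.

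So there is a constant $\lambda<1$ such that $\theta(N)\leq0$ implies $\dim rN\leq\lambda\dim N$. If $N\in\F_\theta$ this applies to each $r^kN$, which is both a submodule and a quotient of $N$. Therefore $r^kN=0$ for some $k=O(1+\log\dim N)$.

As $\p$ varies, finitely many of the elements $r$ generate an $\m$-primary ideal. So $N$ is a quotient of $Q/\m^kQ$ with $k=O(1+\log\dim N)$. Then $\dim N=O((1+\log\dim N)^3)$, which bounds $\dim N$.
\end{proof}

\subsection{The ideal of a stability condition}
Suppose that $\Sp(\La)\subset(-1,1]$, and let $(\T,\F)$ be the torsion pair \eqref{tp}. Note that $\F\subset\F_\theta$ for $\theta=\Im Z$. Define $I(\sigma)\subset\La$ to be the intersection of the kernels of all maps from $\La$ to objects of $\F$. It is a two-sided ideal.

\begin{lemma}\label{ideal}
The spectrum of $I=I(\sigma)$ lies in $(0,2]$.
\end{lemma}

\begin{proof}
The right ideals $J$ with $\La/J\in\F$ are closed under finite intersections. By Chevalley's lemma each ideal $I+\m^n\La$ contains one of them. In particular $\La/I=\varprojlim\La/J$.

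Let $u\colon I\to N$ be a map with $N\in\F$. By the Artin-Rees lemma it extends to $I+\m^n\La$ for large $n$, and hence to some $J$. The kernel $J'\subset J$ of the extension has $\La/J'\in\F$, so it contains $I$. Thus $\Hom(I,\F)=0$. An object of $\P(\leq0)$ has cohomology in non-negative degrees, with $H^0$ in $\F$. This gives the lower bound.

Now let $E$ be semistable of phase greater than $-1$. Then $\Hom(E,\La)=0$ by \eqref{cy}, and
\[\Hom(E,\La/I[-1])=\varprojlim\Hom(E,\La/J[-1])=0.\]
Hence $\Hom(E,I)=0$, and \eqref{cy} gives the upper bound.
\end{proof}

Call $c$ \emph{positive} if $\Im e^{-i\pi c}Z(f_L)>0$ for all $L$. Let $\Omega\subset\Stab$ be the open set of stability conditions for which there are an $\epsilon>0$ and a map of modifications $X\to F$, with cone in $\D$, such that
\[\Sp(X)\subset(-1+\epsilon,\infty),\qquad\Sp(F)\subset(-\infty,1-\epsilon).\]
By Lemma \ref{trunc}, $g(\sigma)$ is defined on $\Omega$.

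\begin{lemma}\label{cuts}
\emph{(a)} If $c$ is good and low then $Z(f_L)\in e^{i\pi c}H$ for all $L$.

\emph{(b)} If $c$ is good and positive then $c$ is low, $c+1$ is good, and $\sigma^b\in\Omega$ for $c<b<c+1$. Moreover $g(\sigma^c)=g(\sigma^{c+1})\,\Phi_{\La/I}$ for an ideal $I$ of finite codimension.

\emph{(c)} If $c+1$ is good, $c$ is positive and $\P(c)=0$, then $c$ is good and $c+1$ is high.
\end{lemma}

\begin{proof}
In (a) and (b) we may assume that $c=0$ and $g(\sigma)=1$.

(a) Let $X$ be a modification with spectrum in $(0,\infty)$. It has no maps to $\A[k]$ for $k<0$, and hence no cohomology in positive degrees. So $Q=H^0(X)$ has no maps to $\F$, and its finite length quotients lie in $\T$. Since $Q_\p\cong\La_\p$, we can apply Lemma \ref{finite}(a).

(b) By Lemma \ref{finite}(b) with $Q=\La$, the ideal $I=I(\sigma)$ has finite codimension. Everything now follows from Lemma \ref{ideal}, using the map of modifications $I\to\La$.

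(c) This is (b) for the dual stability condition and the number $-c$. The assumption $\P(c)=0$ ensures that the endpoints of the intervals play no role.
\end{proof}

Let $\Theta\subset\Stab$ be the set on which $0$ is both good and positive.

\begin{prop}\label{theta}
Let $\sigma\in\Theta$, and let $\phi^-\leq\phi^+$ be the extreme phases in $(0,1)$ of the numbers $Z(f_L)$. Then every $c<\phi^-$ is low and every $c>\phi^+$ is high. Conversely, if some $c>0$ is low and some $c'<1$ is high then $\sigma\in\Theta$.

The set $\Theta$ is contained in $\Omega$, and is open and closed in the set of stability conditions for which $0$ is positive.
\end{prop}

\begin{proof}
By Lemma \ref{cuts}(b) all of $[0,1]$ is good. Every $c\in(\phi^+-1,\phi^-)$ is positive. If $c\geq0$ it is therefore low. If $c<0$ and $\P(c)=0$ then $c+1$ is high by Lemma \ref{cuts}(c). Only countably many slices are nonzero, so the first claim follows.

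For the converse, all numbers near $0$ are low, and are good by Lemma \ref{trunc}(b). So $0$ is positive by Lemma \ref{cuts}(a).

Spectra vary continuously with $\sigma$, and so do $\phi^\pm$. So these two statements show that $\Theta$ is open and closed in the given set. Applying Lemma \ref{cuts}(b) to a small negative $c$ gives $\Theta\subset\Omega$.
\end{proof}

\subsection{Crossing a wall}
Let $G_0\subset\Gamma$ be the subgroup generated by the deformation twists which lie in $\Aut^\dagger$.

\begin{prop}\label{wall}
Every point of $\Omega$ has a neighbourhood on which $g(\sigma)$ takes finitely many values, all lying in one left coset of $G_0$.
\end{prop}

\begin{proof}
Take $X\to F$ as in the definition of $\Omega$, with cone $E$. On a small neighbourhood, which we identify with a convex set of central charges, $g(\sigma)\La$ is the fibre of $F\to E_{\leq-1}$. This is locally constant wherever $E$ has no factor of phase $-1$. The mass of $E$ is locally bounded, so by the support property its factors have finitely many classes $\gamma$. Hence $g$ is constant on each chamber of the finite arrangement of hyperplanes $\Im Z(\gamma)=0$.

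For any $\sigma$ and small $\eta>0$ we have $\sigma^\eta\in g(\sigma)\U$. So every value of $g$ is taken on a chamber, and it remains to compare two adjacent chambers. Choose $\sigma$ on their common wall such that the kernel of $\theta=\Im Z$ in $K$ has rank one, and $Z$ is nonzero on this kernel. The two chambers contain $\sigma^{\pm\eta}$, and $g(\sigma^\eta)=g(\sigma)$. Acting by $\Gamma$, we may assume that $g(\sigma^{-\eta})=1$ for all small $\eta>0$. Then $\sigma\in\Stab^\dagger$ and $\Sp(\La)\subset[-1,1)$. We must show that $g(\sigma)\in G_0$.

The heart $\P([-1,0))$ is a tilt of $\A[-1]$. A stable object of phase $-1$ is simple in this heart, so it lies in $\A$ or in $\A[-1]$. The classes of all such objects are positive multiples of one another, so the same alternative holds for all of them. If $\P(-1)\subset\A[-1]$ then $-1\notin\Sp(\La)$ and $g(\sigma)=1$.

Suppose then that $0\neq\P(-1)\subset\A$. The nonzero modules in the torsion class $\A\cap\P([0,1))$ have $\theta>0$, and those in the torsion-free class $\A\cap\P([-1,0))$ have $\theta\leq0$. It follows that $\P(-1)=\W_\theta$.

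Lemma \ref{window} gives a map $g(\sigma)\La\to\La$ with cone in $\D$. By Lemma \ref{trunc}(a) and uniqueness there is a triangle
\[g(\sigma)\La\lra\La\lra N,\qquad N\in\P(\leq-1).\]
For $Y\in\P(\leq-1)$ we obtain $\Hom(N,Y)=\Hom(\La,Y)$ and $\Ext^1(N,Y)\subset\Ext^1(\La,Y)$. Since $\Sp(\La)\subset[-1,1)$, it follows that $N\in\W_\theta$, and that $N$ is a projective generator representing the forgetful functor on $\W_\theta$.

Put $B=\End(N)$. The universal property of $\La\to N$ gives an algebra map $\La\to B$, which identifies $B$ with $N$ as a right module and $\md B$ with $\W_\theta$. The bimodule complex $[\La\to B]$ restricts to $g(\sigma)\La$, and induces the correct left action because it does so in $\CC/\D$. Hence $g(\sigma)=\Phi_B^{-1}$. This lies in $\Aut^\dagger$ by the remark after Lemma \ref{chart}.
\end{proof}

\section{The main component}

In this section we prove the three theorems of the introduction.

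\subsection{Restriction to the smooth locus}
Let $U^0\subset\Spec R$ be the smooth locus. There $M$ is locally free, so $\Coh(U^0)$ is the quotient of $\md\La$ by the modules supported on the singular locus.

An autoequivalence $\Psi$ is semilinear for an automorphism of the centre $R$. A tilting complex over a commutative local ring is a shift of a free module, and $U^0$ is connected. So over $U^0$ both $\Psi(\La)$ and $\Psi^{-1}(\La)$ are shifts of locally projective modules. Thus a unique shift of $\Psi$ induces an autoequivalence of $\Coh(U^0)$. The group of these is
\[\operatorname{Pic}(U^0)\rtimes\Aut(U^0)=\Cl(R)\rtimes\Aut_\C(R),\]
see \cite{CG}. This defines the homomorphism of Theorem \ref{one}. Twists map to the identity.

Let $h$ be an autoequivalence of $\Coh(U^0)$, and let $M'$ be the reflexive extension of $h(M|_{U^0})$. Then $\End_R(M')\cong\La$. By \cite[Section 8]{IR}, the bimodule $\Hom_R(M,M')$ joining two noncommutative crepant resolutions of a threefold is a tilting module of projective dimension at most one. The corresponding autoequivalence $\Psi$ induces $h$. For a stability condition with $\A=\P(1/2)$ we have $\Sp(\Psi\La)\subset\{1/2,3/2\}$, so $\Psi\in\Aut^\dagger$. Since the shift also lies in $\Aut^\dagger$, the sequence of Theorem \ref{one} is exact.

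\subsection{Isolated singularities}
Here we prove Theorem \ref{two}. Now $U^0=U$, so $G=\Gamma\cap\Aut^\dagger$, and every $f_L$ equals $\delta$. By the uniqueness of modifications,
\[\Theta_n=\Theta\cap\{Z(\delta)=i\}=\bigsqcup_{g\in\Gamma}g(D).\]
By Proposition \ref{theta} this set is open and closed in $\{Z(\delta)=i\}$, and on it $\phi^\pm=1/2$.

Suppose that the slicing of $\tau$ is at distance less than $1/2$ from that of a point of $\Theta_n$. Then $\tau\in\Theta$ by Proposition \ref{theta}. In particular $\Im Z_\tau(\delta)>0$, and we can rotate and rescale $\tau$ within $\Theta$ until $Z(\delta)=i$. So $\C\cdot\Theta_n$ is open and closed in $\Stab$.

The map $\C\times\Theta_n\to\Stab$ is injective. Otherwise two points of $\Theta_n$ differ by a nonzero even shift, and for one of them the number $1$ is low. It is also good, so Lemma \ref{cuts}(a) gives $i\in-H$, which is absurd.

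For $\sigma\in D$, shearing the central charge to $Z-it\Re Z$ with $t>0$ small gives a point of $D\cap\U$. So $D\cap\U$ is dense in $D$, and Lemma \ref{chart} gives the assertions about the central charge. In particular $D$ is connected. We conclude that $\Stab^\dagger\cong\C\times\Stab^\dagger_n$, with $\Stab^\dagger_n=\Stab^\dagger\cap\Theta_n$.

The regions $g(D)$ contained in $\Stab^\dagger_n$ are precisely those with $g\in G$. By Proposition \ref{wall} they are locally finite, and the coset $g(\sigma)G_0$ is constant on $\Stab^\dagger_n$. Hence $G=G_0$.\qed

\subsection{Curves of singularities}
We now complete the proof of Theorem \ref{one}. Let $G_1\subset G$ be the subgroup generated by the twists in $\Aut^\dagger$. It fixes $\delta$.

\begin{lemma}\label{roots}
The hyperplanes $\theta(hf_L)=0$, for $h\in G_1$, are locally finite in the affine space $\{\theta(\delta)=1\}$.
\end{lemma}

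\begin{proof}
Only the finitely many singular primes $\p$ of height two matter. The algebra $\La_\p$ is 2-Calabi-Yau \cite{IR}. So the Euler form on the Grothendieck group of its finite length modules is symmetric, and is non-positive on pairs of distinct simple modules. Its matrix is indecomposable because the centre of the completion of $\La_\p$ is local.

The quotient of $\La_\p$ by a system of parameters has class in the radical of the form. This class involves every simple module, and maps to a positive multiple of $\delta$. By the Perron-Frobenius theorem the form is positive semi-definite with radical of rank one. Twists localise, and so preserve the form. Hence the classes $hf_L$ are finite in number modulo $\Z\delta$.
\end{proof}

Say that $\sigma$ is \emph{reached} if for some $h\in G_1$ we have $h^{-1}\sigma\in\Theta$ and $g(h^{-1}\sigma)\in G_1$. By Propositions \ref{theta} and \ref{wall} this property persists along any path on which $\Im Z(hf_L)>0$ for all $L$.

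Call a piecewise linear path $\sigma_t$ in $\{Z(\delta)=i\}$ \emph{generic} if $Z_t$ is always injective on $K$, and the kernel of $\theta_t=\Im Z_t$ in $K$ always has rank at most one, and is zero at the vertices of the path. A small perturbation makes any path generic, since away from its vertices it need only avoid countably many affine subspaces of codimension at least two.

\begin{prop}\label{reach}
If the initial point of a generic path is reached then so is its final point.
\end{prop}

\begin{proof}
By Lemma \ref{roots} there are only finitely many times to consider. Suppose that $\sigma_t$ is reached for $t<0$ near $0$, and put $\sigma=\sigma_0$ and $\theta=\theta_0$. Acting by $G_1$, we may assume that $\sigma_t\in\Theta$ and $g(\sigma_t)\in G_1$ for these $t$. Then $\theta(f_L)\geq0$ for all $L$, and there is nothing to prove unless equality occurs.

The classes $f_L$ with $\theta(f_L)=0$ are positive multiples of one another, so their charges are real and have the same sign. The duality of Section \ref{dual} reverses this sign and takes twists to inverse twists. It therefore preserves the property of being reached when $\P(0)=0$, which holds for all but countably many $t$. So we may assume that the sign is positive.

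For small $\eta>0$ we then have $\sigma^{-\eta}\in\Theta$ by Proposition \ref{theta}. So $\sigma\in\Omega$ by Lemma \ref{cuts}(b), and $g(\sigma)\in G_1$ by Proposition \ref{wall}. We may thus assume that $g(\sigma)=1$. Put $I=I(\sigma)$.

We first compute $I_\p$ for a prime $\p$ of height two. The proof of Lemma \ref{finite} provides a projective $\La_\p$-module whose simple quotients are exactly the $L$ with $\theta(f_L)>0$. It is nonzero because $\theta(\delta)>0$. Its trace ideal $\fa_\p$ is idempotent and of finite colength. The simple quotients of $\fa_\p$ have $\theta(f_L)>0$, while the composition factors of $\La_\p/\fa_\p$ are the $L$ with $\theta(f_L)=0$.

Almost all the $\fa_\p$ are unit ideals, so they are the localisations of a single ideal $\fa\subset\La$. Lemma \ref{finite}(b) with $Q=\fa$ shows that $\m^n\fa\subset I$ for some $n$. On the other hand the finite length quotients of $I$ lie in $\T$, and so have charge in $H$. By Lemma \ref{finite}(a), $I_\p$ has no simple quotient with $\theta(f_L)=0$. Hence $I_\p=\fa_\p$.

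Now $I_\p$ has projective dimension at most one on either side, and $\End(I_\p)=\La_\p$ since $\La_\p$ is its reflexive hull. Also
\[\Ext^1(I_\p,I_\p)=\Ext^2(\La_\p/I_\p,I_\p)\]
is dual to $\Hom(I_\p,\La_\p/I_\p)$, which vanishes because $I_\p$ is idempotent. By Lemma \ref{ideal} and Proposition \ref{tilt}, the ideal $I$ defines an autoequivalence $h=\Phi_{\La/I}^{-1}$, and $h\in G_1$.

The triangle $h(L)\to L\to L\otimes^{\mathbf L}\La_\p/I_\p$ shows that $\theta(hf_L)=\theta(f_L)$. If this is zero then $L\otimes I_\p=0$, so $h(L)$ is concentrated in degree $-1$ and $hf_L$ is a negative multiple of $f_L$. Therefore $Z(hf_L)\in H$ for all $L$, and $\theta_t(hf_L)>0$ for small $t>0$.

Since $h(\A)\subset\P((0,2])$, we can choose small $\epsilon,t>0$ so that $\tau=h^{-1}\sigma_t$ has the following properties: $\A\subset\P_\tau((\epsilon,2+\epsilon))$, the slice $\P_\tau(\epsilon)$ is zero, and all of $[0,\epsilon]$ is positive. Then $g(\tau^{1+\epsilon})=1$. By Lemma \ref{cuts}(c), $\tau^\epsilon\in\Theta$. By Lemma \ref{cuts}(b), $g(\tau^\epsilon)$ is a twist, and it lies in $\Aut^\dagger$. So $\tau^\epsilon$ is reached. Rotating back, so is $\tau$, and hence so is $\sigma_t$.
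\end{proof}

Now let $\Psi\in G$. Take $\sigma$ with $\A\subset\P((0,1))$ and $Z(\delta)=i$; it is reached. Join $\sigma$ to $\Psi\sigma$ by a path on which $Z(\delta)\neq0$, normalise the path using the action of $\C$, and perturb it to be generic. The final point has heart $\Psi(\A)[2k]$ for some $k$. By Proposition \ref{reach} there is an $h\in G_1$ such that $\Psi'=h^{-1}\Psi[2k]$ takes $\A$ to a tilt of $\A$.

It follows that $\Psi'(\La)$ is a complex of projectives in degrees $-1$ and $0$. Over $U^0$ it is isomorphic to $\La[2k]$, so $k=0$ and its differential is injective. Thus $\Psi'$ is given by a bimodule $J$ of projective dimension at most one, isomorphic to $\La$ over $U^0$. Such a module has no nonzero submodule supported in codimension at least two, so $J$ is an ideal in its reflexive hull $\La$. Hence $\Psi'=\Phi_{\La/J}^{-1}\in G_1$, and $G=G_1$.\qed

\subsection{Graded singularities}
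It remains to prove Theorem \ref{three}. Let $\Phi_B$ be a deformation twist, and let $S_1,\dots,S_k$ be the simple objects of $\W_\theta=\md B$. The connected group $\C^*$ permutes their isomorphism classes, and hence fixes them. So the $S_j$ can be graded. So can their projective covers in $\W_\theta$, which are iterated universal extensions. The basic algebra $B'$ of $B$ is therefore graded.

The arrows of the quiver of $B'$ are dual to $\Ext^1_\La(S_i,S_j)$. The quiver is symmetric, because the Euler form is skew and the classes $[S_j]$ are proportional. Since $\W_\theta$ is closed under extensions, $\Ext^2_{B'}$ embeds in $\Ext^2_\La$. By the graded form of \eqref{cy}, $B'$ is the completed path algebra modulo one homogeneous relation $r_a$ for each arrow $a$. This relation runs in the opposite direction to $a$, involves only paths of length at least two, and has degree $1-\deg a$. We show that finite-dimensionality of $B'$ forces the quiver to have no arrows.

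Suppose there are loops. Choose one, $a$, whose degree $d$ maximises $|d-1/3|$. Some relation $r_b$, with $b$ a loop, must contain a power $a^m$ with $m\geq2$. Then $\deg b=1-md$. But $|2/3-md|>|d-1/3|$ for every integer $d$. So there are no loops.

Suppose two vertices are joined by arrows $a_1,\dots,a_n$ in one direction and $b_1,\dots,b_n$ in the other, with $n\geq1$. Choose $a=a_i$ and $b=b_j$ so that $\mu=\deg a+\deg b$ maximises $|\mu-1/2|$. Then the degrees of $a$ and $b$ are both maximal or both minimal, and every two-cycle on these vertices has degree between $\mu$ and $1-\mu$. Exchanging the vertices if necessary, we may assume that if all the $b_j$ have the same degree then so do all the $a_i$.

Set to zero every arrow except $b$ and the $s$ arrows $a_i$ having the same degree as $a$. If a relation $r_{b'}$, respectively $r_{a'}$, survives, then
\[\deg a+\deg b'=1-m\mu,\qquad\text{respectively}\qquad\deg a'+\deg b=1-m\mu,\]
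for some $m\geq1$. By the choice of $\mu$ the right hand side must equal $1-\mu$, the opposite extreme. In the second case all the $b_j$ have the same degree while $\deg a'\neq\deg a$, and this was excluded. In the first case all the $a_i$ have the same degree, so $s=n$, and $b'\neq b$.

Thus fewer than $s$ relations survive. Putting $b=1$ and $a_i=y_i$ maps a corner algebra of $B'$ onto the quotient of $\C[[y_1,\dots,y_s]]$ by fewer than $s$ non-units. This is infinite-dimensional, a contradiction.

So the $S_j$ are mutually orthogonal spherical objects. The Grothendieck group of graded finite length modules is $K[q^{\pm1}]$. With a suitable convention for $q$, its sesquilinear Euler form satisfies $\chi_q(S_i,S_j)=\delta_{ij}(1-q)$. If $k\geq2$, some combination $y=n_1[S_1]-n_2[S_2]$ with positive integers $n_1,n_2$ vanishes at $q=1$. Then $\chi_q(y,y)$ is divisible by $(1-q)^2$, whereas it equals $(n_1^2+n_2^2)(1-q)$. Hence $k=1$, so $B=\End_\C(S_1)$ and $\Phi_B=\Phi_{S_1}$.

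Finally we check the hypothesis in the examples. For a del Pezzo surface take the grading given by scaling the fibres of the canonical bundle. For a toric singularity the volume form transforms by a primitive character of the torus, and we take a cocharacter on which it has value one. The algebras of \cite{VdB,BS,Bro} are graded for these choices. The last assertion of Theorem \ref{three} now follows from Theorem \ref{two}.\qed

\end{document}
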